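\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Conj}{Conjecture}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\def\F{\mathbb F}
\def\Fb{\overline{\mathbb F}}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\Aff{\mathbb A}
\def\Gm{\mathbb G_{\rm m}}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\A{\mathcal A}
\def\K{\mathcal K}
\def\LL{\mathcal L}
\def\OO{\mathcal O}
\def\rad{\operatorname{rad}}
\def\tr{\operatorname{tr}}
\def\Res{\operatorname{Res}}
\def\Fr{{\rm Fr}}

\begin{document}

\title{Difference sets and powers of polynomials over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B30; Secondary 11T55, 11L20, 14F20}

\begin{abstract}
Let $k\geq4$ and let $\F_q$ have characteristic at least $n$. We show that the largest set of polynomials of degree less than $n$, no two of which differ by a $k$-th power, has size $q^{(1-\frac1{2k})n+O_k(1)}$, up to a factor $n^{O(n)}$. Thus the exponent in the Furstenberg--S\'ark\"ozy theorem over large finite fields is exactly $1-\frac1{2k}$. For squares and cubes the exponent is at most $6/7$. The proof combines a level inequality for Fourier coefficients with square-root cancellation in exponential sums over $k$-th powers of primes.
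\end{abstract}
\maketitle

\section{Introduction}

For $k\geq2$, call a subset of a ring \emph{$k$-admissible} if no two distinct elements of it differ by a $k$-th power, and put
$$
D_k(N)=\max\{|A|:\,A\subseteq\{1,\ldots,N\}\text{ is $k$-admissible}\}.
$$
The study of this function began with Furstenberg \cite{Fu} and S\'ark\"ozy \cite{Sa}, who answered a question of Lov\'asz on squares.

\begin{Thm}
For every $k\geq2$ we have $D_k(N)=o(N)$.
\end{Thm}

Li and Pan \cite{LP} showed that the variable may be confined to the shifted primes.

\begin{Thm}
If $\psi\in\mathbb Q[x]$ vanishes at $0$, then the difference set of any set of positive upper density contains $\psi(p-1)$ for some prime $p$.
\end{Thm}

Their two conjectures on longer patterns were proved in \cite{WZ} and \cite{LW}; see \cite{KMTT} for quantitative work. Their argument needs density $1/\log\log\log N$, which they expected to be far from the truth. After a long series of improvements, including \cite{BM}, \cite{Gr24} and \cite{GS}, power savings are now available in both theorems \cite{O1}, \cite{O2}, \cite{O3}. What remains is to find the true exponent, and this is not known for any $k$. For squares, the constructions of Ruzsa \cite{Ru} and Krachun \cite{Kr} show that it exceeds $0.752$, while the saving in \cite{O1} is extremely small.

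The same gap appears in $\F_q[t]$, where the problem was studied by L\^e and Liu \cite{LL}. Let $p$ be the characteristic, and let $D_k(q,n)$ be the largest size of a $k$-admissible set of polynomials of degree less than $n$. By the polynomial method, Green \cite{Gr17} obtained:

\medskip
{\it $D_k(q,n)\ll q^{(1-c)n}$, where $c=c(k,q)\asymp_k1/\log q$.}
\medskip

\noindent Adapting Ruzsa's construction, Naslund \cite{Na} showed:

\medskip
{\it If $(k,q-1)>1$ and $2k\mid n$, then $D_k(q,n)\geq q^{(1-\frac1{2k})n}$.}
\medskip

\noindent We prove that over large fields Naslund's exponent is the correct one for every $k\geq4$.

\begin{Thm}\label{main}
Suppose that $2\leq k<n\leq p$. If $k\geq4$, then
$$
q^{(1-\frac1{2k})n-k}\leq D_k(q,n)\leq n^{Cn/k}\,q^{(1-\frac1{2k})n+\frac12}.
$$
If $k=2$ or $3$, the lower bound still holds, and $D_k(q,n)\leq n^{Cn}q^{\frac67n+\frac12}$. Here $C$ is an absolute constant.
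\end{Thm}

\begin{Cor}\label{cor}
Fix $k\geq4$. Let $n\to\infty$ with $p\geq n$ and $\log q/\log n\to\infty$, and write $N=q^n$. Then
$$
D_k(q,n)=N^{1-\frac1{2k}+o(1)}.
$$
The same formula holds for the largest $k$-admissible set of monic irreducible polynomials of degree $n$.
\end{Cor}

\begin{proof}
The factors $n^{Cn}$ and $q^k$ are $N^{o(1)}$, which gives the first assertion. Admissibility is invariant under translation, so $D_k(q,n)$ also bounds sets of irreducibles. Conversely, at least a proportion $1/(2n)$ of the monic polynomials of degree $n$ are irreducible. Hence some translate of an extremal set contains at least $D_k(q,n)/(2n)$ of them.
\end{proof}

Although Theorem \ref{main} does not mention primes, its proof depends on them. The complete sum of $k$-th powers to a modulus of degree $d$ may save as little as $q^{-d/k}$, which is too weak for us. Over primes the saving is essentially $q^{-d/2}$.

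Let $V_M$ be the space of polynomials of degree at most $M$, and let $e(x)=\exp(2\pi i\operatorname{Tr}(x)/p)$ for $x\in\F_q$. For a linear functional $\alpha$ on $V_M$, let $d(\alpha)$ be the least $d$ for which there is a nonzero $G\in V_d$ with $\alpha(GV_{M-d})=0$. This is the degree of the denominator in a rational approximation to $\alpha$. For a functional $\alpha$ on $V_{km}$ put
$$
T(\alpha)=\sum_{\deg u=m}\Lambda(u)e(\alpha(u^k)),
$$
where $\Lambda$ is the von Mangoldt function and $u$ need not be monic.

\begin{Thm}\label{weyl}
There is an absolute constant $C_0$ such that, for $k\geq2$, $m\geq1$ and $p>km$,
$$
|T(\alpha)|\leq q^{m+1}\big((km)^{C_0}q^{-1/2}\big)^{\min\{d(\alpha),m\}}.
$$
\end{Thm}

Bounding an exponential sum through a singular locus goes back to Katz \cite{Ka99}. Sawin \cite{SaW}, following an idea of Pugin, applied this to Waring's problem, and our Lemma \ref{sing} is a variant of his tangent space computation. We detect $\Lambda$ by a cyclic permutation of the roots, as in \cite{SaS}. In our setting, however, the dimension of the singular locus is too large to give Theorem \ref{weyl}. We show that the singularities attached to a denominator do not change when the numerator varies. A mean square over numerators then yields a bound for each single numerator, in the spirit of Hooley's method of moments \cite{Ho}.

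The other ingredient is Lemma \ref{level}, an analogue of the arithmetic level-$d$ inequality of Green and Sawhney \cite{GS}, which rests on global hypercontractivity \cite{KLM}. We need a form with no loss in the exponent. It comes from a Cauchy--Schwarz inequality comparing level $d$ with level $2d$.

The upper bounds in Theorem \ref{main} are nontrivial only when $q$ exceeds a fixed power of $n$. We prove nothing new for fixed $q$ or for the integers, and we do not reach the lower bound for squares and cubes. The following statements seem plausible.

\begin{Conj}
For $k\geq2$ and $\epsilon>0$, if $p$ is large in terms of $k$ and $\epsilon$, then $D_k(q,n)\ll_qq^{(1-\frac1{2k}+\epsilon)n}$ for all $n$.
\end{Conj}

\begin{Conj}
Corollary \ref{cor} remains true if only the differences $(P-1)^k$, with $P$ irreducible, are forbidden.
\end{Conj}

Section 2 contains the level inequality. In Section 3 we deduce Theorem \ref{main} from Theorem \ref{weyl}, which is proved in Section 4. Implied constants are absolute unless stated otherwise, and $\E$ denotes an average.

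\section{Some Lemmas on Fourier Coefficients}

We regard $V_M$ as the space of binary forms of degree $M$, so that a polynomial of degree $M-j$ has a zero of order $j$ at infinity. The letters $G,R,S$ denote nonzero forms. In sums we take one form from each class modulo scalars.

Let $\deg G=d\leq M$, and let $\OO_G$ be the ring of functions on the subscheme $\{G=0\}$ of $\PP^1$. Then $V_M/GV_{M-d}$ is a free $\OO_G$-module of rank one. When $G$ does not vanish at infinity, both are simply $\F_q[t]/(G)$.

Say that $G$ \emph{annihilates} $\alpha\in V_M^*$ if $\alpha(GV_{M-d})=0$. Say that $G$ is a \emph{denominator} of $\alpha$ if, in addition, no proper divisor of $G$ annihilates $\alpha$. Equivalently, $\alpha$ is a functional on $V_M/GV_{M-d}$ which vanishes on no nonzero submodule. Write $\A_G$ for the set of $\alpha$ having the denominator $G$, so that $\A_1=\{0\}$. A functional may have several denominators. The following facts are immediate from the module structure and the Chinese remainder theorem.

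\medskip\noindent (i) If $G$ and $G'$ annihilate $\alpha$ and their least common multiple has degree at most $M$, then $(G,G')$ annihilates $\alpha$.

\medskip\noindent (ii) If $(S,S')=1$ and $\deg SS'\leq M$, then $(\beta,\beta')\mapsto\beta-\beta'$ is a bijection from $\A_S\times\A_{S'}$ to $\A_{SS'}$.

\medskip\noindent (iii) If $\alpha\in\A_{RS}$, then the functional $y\mapsto\alpha(Ry)$ on $V_{M-\deg R}$ has the denominator $S$.

\medskip
For $g:V_M\to[0,\infty)$ and $0\leq d\leq M$, define
$$
\hat g(\alpha)=\E_xg(x)e(\alpha(x)),\qquad
E_d(g)=\sum_{\deg G\leq d}\ \sum_{\alpha\in\A_G}|\hat g(\alpha)|^2.
$$
For $b\in V_M$ let $g_{R,b}(y)=g(b+Ry)$, a function on $V_{M-\deg R}$.

\begin{Lem}\label{sieve}
$E_d(g)\leq(1+q^{2d-M})\,\E g^2$.
\end{Lem}

\begin{proof}
By Parseval's identity, it is enough to show that each $\alpha$ has at most $1+q^{2d-M}$ denominators of degree at most $d$. Let $G_1$ be one of least degree $d_1$, and let $d_1\leq j\leq d$. The map $(G,x)\mapsto\alpha(Gx)$ on $V_j\times V_{M-j}$ factors through a perfect pairing of two free $\OO_{G_1}$-modules of rank one, and $V_j$ maps onto the first of them.

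If $M-j\geq d_1-1$, then $V_{M-j}$ maps onto the second. So every annihilator in $V_j$ is a multiple of $G_1$, and only $G_1$ itself is a denominator. Otherwise $V_{M-j}$ injects into the second module, and the annihilators in $V_j$ form, with $0$, a space of dimension $2j-M$. Finally,
$$
\sum_{M/2<j\leq d}\frac{q^{2j-M}-1}{q-1}\leq q^{2d-M}.\qedhere
$$
\end{proof}

\begin{Lem}\label{double}
If $2d\leq M$, then
$$
E_d(g)\leq4^d\,\E g\cdot\max_{\deg R\leq d,\ b\in V_M}E_{2d-2\deg R}(g_{R,b})^{1/2}.
$$
\end{Lem}

\begin{proof}
Write $E=E_d(g)$ and put
$$
\phi_G(x)=\sum_{\alpha\in\A_G}\overline{\hat g(\alpha)}\,e(\alpha(x)),\qquad \Phi=\sum_{\deg G\leq d}\phi_G.
$$
Then $\E g\Phi=\sum_G\E|\phi_G|^2=E$. As $g\geq0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
E^2\leq\E g\cdot\E g|\Phi|^2.
\end{equation}
Sorting pairs of denominators by their greatest common divisor $R$, we have
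$$
|\Phi|^2=\sum_{\deg R\leq d}\Psi_R,\qquad
\Psi_R=\sum_{\substack{(S,S')=1\\ \deg S,\,\deg S'\leq d-\deg R}}\phi_{RS}\overline{\phi_{RS'}}.
$$
Fix $R$, of degree $r$, and fix $b$. By (iii), the function $y\mapsto\phi_{RS}(b+Ry)$ has all its frequencies in $\A_S$. Let $n_S(R,b)$ be its mean square. By (ii), the term $(S,S')$ of $\Psi_R(b+Ry)$ has its frequencies in $\A_{SS'}$, and the sum of the squared moduli of its coefficients is $n_Sn_{S'}$. A form of degree at most $2d$ has at most $4^d$ factorizations $SS'$. Hence, by Cauchy--Schwarz,
$$
|\E_y\,g_{R,b}(y)\Psi_R(b+Ry)|\leq2^d\,E_{2d-2r}(g_{R,b})^{1/2}\sum_Sn_S(R,b).
$$
Now average over $b$ and sum over $R$. We have $\E_b\,n_S(R,b)=\E|\phi_{RS}|^2$, and each $G$ has at most $2^d$ factorizations $RS$. Thus $\E g|\Phi|^2$ is at most $4^dE$ times the maximum in the statement, and the lemma follows from (\ref{cs}).
\end{proof}

\begin{Lem}\label{level}
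Let $w=q^\sigma$ with $0<\sigma\leq1/2$, and let $0<h\leq M/(4-\sigma)$. Suppose that $f:V_M\to[0,w^h]$ satisfies $\E f_{R,b}\leq w^{\deg R}$ for all $R$ and $b$. Then
$$
E_d(f)\leq2(9M^2w)^d\qquad(1\leq d\leq h).
$$
\end{Lem}

\begin{proof}
For integers $\rho,d\geq0$ with $\rho+d\leq2h$, let $E(\rho,d)$ be the maximum of $E_d(f_{R,b})$ over all $b$ and all $R$ of degree $\rho$. This is defined because $2h\leq M$. Put $\Gamma(0)=1$ and $\Gamma(d)=(3M/d)^{2d}$. This function increases on $[0,M]$ and satisfies $4^d\Gamma(2d)^{1/2}=\Gamma(d)$. Let
$$
\kappa=\max_{\rho+d\leq2h}\frac{E(\rho,d)}{\Gamma(d)w^{2\rho+d}}.
$$
It suffices to prove that $\kappa\leq2$.

Suppose first that $s=\rho+d\geq h$. Lemma \ref{sieve} gives
$$
E(\rho,d)\leq(1+q^{2s-M})w^{\rho+h}.
$$
Since $(2-\sigma)s+\sigma h\leq(4-\sigma)h\leq M$, we have $q^{2s-M}\leq w^{s-h}$. So $E(\rho,d)\leq2w^{2\rho+d}$.

Suppose next that $\rho+d<h$. Then $2d\leq M-\rho$, and Lemma \ref{double} gives
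\begin{align*}
E(\rho,d)&\leq4^dw^\rho\max_{0\leq r\leq d}E(\rho+r,2d-2r)^{1/2}\\
&\leq4^dw^\rho\big(\kappa\,\Gamma(2d)w^{2\rho+2d}\big)^{1/2}=\kappa^{1/2}\,\Gamma(d)w^{2\rho+d}.
\end{align*}
Therefore $\kappa\leq\max\{2,\kappa^{1/2}\}$, whence $\kappa\leq2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $m_0=\lfloor(n-1)/k\rfloor$, so that $n/k-1\leq m_0<n/k$.

We begin with the lower bound. It is Naslund's construction, carried out at primes of a suitable degree. Let $\nu<k$ be the order of $q$ modulo $k$, and choose $\beta\in\F_{q^\nu}$ which is not a $k$-th power. Take distinct monic irreducibles $P_1,P_2$ of degree $\nu$, and identify both residue fields with $\F_{q^\nu}$. Write $x_{i,j}\in\F_{q^\nu}$ for the digit of $x$ in position $kj$ in base $P_i$. With $J=\lceil(m_0+1)/(2\nu)\rceil$, let
$$
A=\{x:\,\deg x<n,\ x_{2,j}=\beta x_{1,j}\text{ for }0\leq j<J\}.
$$
This is a subspace of codimension at most $\nu J\leq n/(2k)+k$.

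Suppose that $x=u^k\in A$ with $u\neq0$, and let $j$ be the smaller of the orders of $u$ at $P_1$ and $P_2$. Then $2\nu j\leq m_0$, so $j<J$. The digits $x_{1,j}$ and $x_{2,j}$ are $k$-th powers and are not both zero. This contradicts $x_{2,j}=\beta x_{1,j}$. Hence $A$ is $k$-admissible, and the lower bound follows.

We turn to the upper bounds. Let $\delta_m$ be the largest density of a $k$-admissible subset of $V_{km}$. Splitting into cosets of $V_{km_0}$ shows that $D_k(q,n)\leq\delta_{m_0}q^n$. Put
$$
\eta=n^{C_0}q^{-1/2},\qquad L=100n^{C_0+2},\qquad w=q^{1/2}/L.
$$
It is enough to prove that
\begin{equation}\label{goal}
\delta_{m_0}\leq\begin{cases}(Lq^{-1/2})^{m_0}&\text{if }k\geq4,\\ (Lq^{-1/7})^{km_0}&\text{if }k=2,3.\end{cases}
\end{equation}
This is trivial if $w\leq1$. So let $w=q^\sigma$ with $0<\sigma<1/2$, and put
$$
\theta=\min\Big\{1,\frac k{4-\sigma}\Big\}\geq\frac12.
$$
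We claim that
\begin{equation}\label{claim}
\delta_m\leq w^{-\theta m}\qquad(0\leq m\leq m_0).
\end{equation}
This implies (\ref{goal}). Indeed $\theta=1$ for $k\geq4$, while for $k=2,3$ we have $\sigma\theta/k=\sigma/(4-\sigma)\geq1/7-(1/2-\sigma)$.

The claim holds for $m=0$. Suppose that $m\geq1$ is the least value for which it fails, and write $M=km$ and $h=\theta m$. Let $A\subseteq V_M$ be $k$-admissible of density $\delta>w^{-h}$, and let $f=\delta^{-1}{\bf 1}_A$. Then $\E f=1$ and $f\leq w^h$.

Let $R$ have degree $r$ with $1\leq r\leq m$. For each $b$, the set $\{y\in V_{k(m-r)}:\,b+R^ky\in A\}$ is $k$-admissible. Every coset of $RV_{M-r}$ is a union of cosets of $R^kV_{k(m-r)}$. Hence, by the minimality of $m$,
$$
\E f_{R,b}\leq\delta_{m-r}/\delta\leq w^{\theta r}\leq w^r.
$$
For $r>m$ the same bound follows from $f\leq w^h$. So Lemma \ref{level} applies to $f$.

Since $A$ is $k$-admissible,
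$$
0=\sum_{\deg u=m}\Lambda(u)\,\E_xf(x)f(x+u^k)=\sum_{\alpha\in V_M^*}|\hat f(\alpha)|^2T(\alpha).
$$
The term $\alpha=0$ equals $(q-1)q^m\geq q^{m+1}/2$. As $M<n\leq p$, Theorem \ref{weyl} gives
$$
\frac12\leq\sum_{\alpha\neq0}|\hat f(\alpha)|^2\eta^{\min\{d(\alpha),m\}}.
$$
We use Lemma \ref{level} for the terms with $d(\alpha)\leq h$. For the others we use $h\leq m$ and $\sum|\hat f(\alpha)|^2=\E f^2\leq w^h$. Since $w\eta=1/(100n^2)$ and $h\geq1/2$, we obtain
$$
\frac12\leq2\sum_{d\geq1}(9M^2w\eta)^d+(w\eta)^h\leq\frac{18}{91}+\frac1{10}<\frac12.
$$
This contradiction proves (\ref{claim}).\qed

\begin{Rem}
The condition $k\geq4$ enters only through the hypothesis $h\leq M/(4-\sigma)$ of Lemma \ref{level}. It limits the saving to $1/7$, which exceeds $1/(2k)$ exactly when $k\geq4$.
\end{Rem}

\section{Proof of Theorem \ref{weyl}}

Let $M=km<p$. We may assume that $\alpha\neq0$. For a nonzero form $u\in V_m$, put $\Lambda(u)=\deg P$ if the divisor of $u$ is a multiple of a closed point $P$ of $\PP^1$, and $\Lambda(u)=0$ otherwise. In this section we let $T(\alpha)$ run over all nonzero $u\in V_m$. This only adds the $q-1$ constants, which is harmless, and it makes the problem invariant under ${\rm GL}_2(\F_q)$.

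\begin{Lem}\label{small}
If $d=d(\alpha)\leq m/2$, then $|T(\alpha)|\leq(4k)^dq^{m+1-d/2}$.
\end{Lem}

\begin{proof}
Let $G$ be a denominator of degree $d$. As $d<q$, we may change variables so that $G$ does not vanish at infinity. For $c\in\F_q^\times$, expand the function $u\mapsto e(\alpha(c^ku^k))$ on $\OO_G^\times$ in Dirichlet characters. By Parseval's identity, the moduli of the coefficients have sum at most $q^{d/2}$.

The coefficient of the principal character is a product of local means over the prime powers $P^j\,\|\,G$. If $j\geq2$, the local mean vanishes, as one sees by replacing $u$ with $u(1+P^{j-1}v)$ and summing over $v$. If $j=1$, the bound for Gauss sums shows that it has modulus at most $2kq^{-\deg P/2}$.

For nonprincipal $\chi$, Weil's theorem bounds the sum of $\Lambda(u)\chi(u)$ over monic $u$ of degree $m$ by $dq^{m/2}$. The monic $u$ not coprime to $G$ contribute at most $d$. Thus
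$$
|T(\alpha)|\leq q\big((2k)^dq^{m-d/2}+dq^{(m+d)/2}+d+1\big),
$$
and $(m+d)/2\leq m-d/2$.
\end{proof}

In the next three lemmas we work over an algebraic closure $\Fb$ of $\F_q$. Denominators and the facts (i)--(iii) make sense over any field. Let $X=(\PP^1)^m$. To $z=(z_1,\ldots,z_m)\in X$ attach the form $u\in V_m$ with these roots, which is determined up to a scalar. Then $F=\alpha(u^k)$ is a section of the ample line bundle $\OO(k,\ldots,k)$. Let $Z$ be its zero set, and let $\Sigma_\alpha$ be the set where $F=dF=0$.

Write $\rad u$ for the product of the distinct linear factors of $u$. Differentiating in each root and using partial fractions, we see that $z\in\Sigma_\alpha$ if and only if $\alpha(u^k\xi)=0$ for every rational function $\xi$ whose poles are simple and lie among the roots of $u$. In other words, $u^k/\rad u$ annihilates $\alpha$. Hence $\Sigma_\alpha$ is the union, over the denominators $G$ of $\alpha$, of the closed sets
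$$
C_G=\{z\in X:\,G\text{ divides }u^k/\rad u\}.
$$
By (i), distinct denominators of $\alpha$ give disjoint sets.

\begin{Lem}\label{sing}
Every irreducible component of $\Sigma_\alpha$ lies in a single $C_G$. Consequently $\Sigma_\alpha$ is the disjoint union of finitely many of these sets.
\end{Lem}

\begin{proof}
Let $u$ be the form attached to the generic point of a component. Over the function field of that component, $\alpha$ has a denominator $G$ dividing $u^k/\rad u$. We must show that $G$ is defined over $\Fb$. As a polynomial, write $G=\prod_i(t-y_i)^{\gamma_i}$ with distinct $y_i$ and $1\leq\gamma_i<p$. Let $l$ be $M$ minus the degree of the form $G$, so that $l\geq\deg\rad u$.

Suppose that the field generated by the $y_i$ is larger than $\Fb$. Then it has a nonzero $\Fb$-derivation $\partial$. Let $R$ be the product of those $t-y_i$ with $\partial y_i\neq0$, and let $r$ be its degree, so that $1\leq r\leq l$. We have
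$$
\partial G=-G\sum_i\frac{\gamma_i\,\partial y_i}{t-y_i}=\frac GR\,B,
$$
where $\deg B<r$, and $B$ is coprime to $R$ because $p\nmid\gamma_i$.

Apply $\partial$ to the relations $\alpha(Gt^j)=0$ for $0\leq j\leq l$. It follows that $\alpha$ vanishes on $(G/R)(RV_l+BV_l)$. Since $l\geq r$, the space $BV_l$ contains every residue modulo $R$. So $RV_l+BV_l=V_{l+r}$, and $G/R$ annihilates $\alpha$. This is impossible, since $G$ is a denominator.
\end{proof}

Now fix $G$ of degree $d\geq1$ with $C_G\neq\emptyset$, and let $\alpha$ vary. We regard $\A_G$ as a variety, namely a dense open subset of the $d$-dimensional space of functionals annihilated by $G$.

\begin{Lem}\label{generic}
We have $\Sigma_\alpha=C_G$ for all $\alpha$ in a dense open subset of $\A_G$.
\end{Lem}

\begin{proof}
Let $\alpha\in\A_G$ and $z\in\Sigma_\alpha\setminus C_G$. Then $G\nmid u^k$, since otherwise (i) would show that $G$ divides $u^k/\rad u$. So $u^k$ generates a nonzero submodule $H$ of $V_M/GV_{M-d}$, isomorphic to $\OO_{G_1}$ with $G_1=G/(G,u^k)$.

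Suppose that $u$ has $r$ distinct roots which are not roots of $G$. The rational functions $\xi$ with at most simple poles at these roots, and no other poles, form a space of dimension $r+1$. The products $u^k\xi$ span a subspace of $H$ of dimension $\min\{r+1,\dim H\}$, on which $\alpha$ vanishes. This subspace is not $H$, because $G$ is a denominator. So $\alpha$ satisfies $r+1$ independent linear conditions determined by $z$.

The points $z$ with a given value of $r$ form a set of dimension at most $r$. Hence the pairs $(\alpha,z)$ with $z\in\Sigma_\alpha\setminus C_G$ form a set of dimension at most $d-1$, which cannot dominate $\A_G$.
\end{proof}

\begin{Lem}\label{normal}
Each point of $C_G\times\A_G$ has an \'etale neighbourhood $W$ in $X\times\A_G$ with an \'etale map $W\to\Aff^m\times\A_G$ over $\A_G$, under which a local equation for $F$ and the set $C_G\times\A_G$ are both pulled back from $\Aff^m$.
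\end{Lem}

\begin{proof}
Choose the coordinate $t$ so that all roots of $G$ are finite. Then $\alpha(v)=\sum_{G(s)=0}\Res_{t=s}(av/G)\,dt$, where the numerator $a$ is a unit modulo $G$ and depends linearly on $\alpha$.

Fix a root $s$ of $G$, of multiplicity $j$, and put $x=t-s$. Let $I$ be the set of indices $i$ with $z_i=s$ at the given point. Put $\mu=|I|$, and $y_i=z_i-s$ for $i\in I$. The definition of $C_G$ gives $k\mu>j$. Near the given point we normalize each linear factor of $u$, taking it to be $x-y_i$ for $i\in I$. Then $F=\sum_sF_s$, where
$$
F_s=\Res_{x=0}\,x^{-j}U(x)\prod_{i\in I}(x-y_i)^k\,dx.
$$
Here $U$ is a polynomial of degree less than $j$, whose coefficients are regular functions on the neighbourhood and whose constant term is a unit.

We remove $U$ by a change of variable $\varphi(x)=xv(x)$, where $\deg v<j$ and $v(0)\neq0$. By the invariance of the residue,
\begin{equation}\label{nf}
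F_s=\Res_{x=0}\,x^{-j}\prod_{i\in I}\big(x-\varphi(y_i)\big)^k\,dx
\end{equation}
provided that
\begin{equation}\label{implicit}
v(x)^{-j}\varphi'(x)\prod_{i\in I}\Big(\frac{\varphi(x)-\varphi(y_i)}{x-y_i}\Big)^k\equiv U(x)\pmod{x^j}.
\end{equation}
This is a system of $j$ equations in the $j$ coefficients of $v$. When all $y_i=0$, its left side is
$$
v^{\lambda-1}(xv)'=\lambda^{-1}x^{1-\lambda}(x^\lambda v^\lambda)',\qquad\lambda=k\mu-j+1.
$$
This is the map $v\mapsto v^\lambda$ on the units modulo $x^j$, followed by the linear map $x^l\mapsto\lambda^{-1}(\lambda+l)x^l$ for $0\leq l<j$. Since $1\leq\lambda+l\leq k\mu<p$, both maps are \'etale and surjective on the units. So (\ref{implicit}) has a solution at the given point, and this solution extends to an \'etale neighbourhood.

Do this for every $s$. Use $\varphi(y_i)$ in place of $y_i$, and keep the remaining coordinates. At the given point $d\varphi(y_i)=v(0)\,dy_i$, so we obtain an \'etale map over $\A_G$. By (\ref{nf}), $F$ is a fixed polynomial in the new coordinates. Finally, $\varphi(y_i)$ is a unit times $y_i$, and near the given point membership of $C_G$ depends only on which $y_i$ vanish.
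\end{proof}

Fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb C$. We use the trace formula, Artin's vanishing theorem and the base change theorems of \'etale cohomology \cite{SGA}, together with Deligne's theory of weights \cite{De}. The next lemma is a standard consequence of that theory.

\begin{Lem}\label{weights}
Let $Y$ be a smooth geometrically connected variety over $\F_q$, with a dense open subset $Y^\circ$. Let $\mathcal F_1,\ldots,\mathcal F_s$ be mixed lisse sheaves on $Y$, let $|c_1|=\cdots=|c_s|=1$, and for $y\in Y(\F_{q^\nu})$ put $L_\nu(y)=\sum_jc_j\tr(\Fr_y\,|\,\mathcal F_j)$. Suppose that the mean of $|L_\nu|^2$ on $Y^\circ(\F_{q^\nu})$ is $O(q^{\nu\omega})$, with a constant independent of $\nu$. Then
$$
|L_1(y)|\leq q^{\omega/2}\sum_j\operatorname{rank}\mathcal F_j\qquad\text{for every }y\in Y(\F_q).
$$
\end{Lem}

\begin{proof}
Write $L_\nu=\sum_\rho c_\rho\tr\rho$, where $\rho$ runs over the distinct irreducible constituents of the $\mathcal F_j$. Each $\rho$ is pure \cite[3.4.1]{De}. It suffices to show that the largest weight $\omega'$ of a constituent with $c_\rho\neq0$ is at most $\omega$.

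Let $\rho$ and $\rho'$ have weight $\omega'$. By the trace formula and \cite[3.3.1]{De}, the mean of $q^{-\nu\omega'}\tr\rho\,\overline{\tr\rho'}$ on $Y^\circ(\F_{q^\nu})$ is, up to $o(1)$, the trace of $\Fr^\nu$ on the geometric coinvariants of $\rho\otimes\rho'^\vee$. The eigenvalues of $\Fr$ there have modulus one, and $1$ is among them if and only if $\rho\cong\rho'$. Constituents of smaller weight contribute $o(1)$. Hence the Ces\`aro limit in $\nu$ of the mean of $q^{-\nu\omega'}|L_\nu|^2$ is positive. This forces $\omega'\leq\omega$.
\end{proof}

We can now estimate $T(\alpha)$. Let
$$
\widetilde X=\{(u,z):\,0\neq u\in V_m,\ z\in X,\ \operatorname{div}u=z_1+\cdots+z_m\}.
$$
The projection $\pi:\widetilde X\to X$ is a $\Gm$-bundle. Let $\LL$ be the Artin--Schreier sheaf on $\widetilde X$ with trace function $e(\alpha(u^k))$, and let $\tau$ permute the $z_i$ cyclically. Above a nonzero $\F_q$-rational form $u$ there are exactly $\Lambda(u)$ fixed points of $\tau\Fr$. So the trace formula gives
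$$
T(\alpha)=\sum_i(-1)^i\tr\big(\tau\Fr\,|\,H^i_c(\widetilde X,\LL)\big),
$$
where cohomology is taken over $\Fb$. The group $H^i_c$ has weights at most $i$.

By Katz \cite[Theorem 12]{Ka01}, the Artin--Schreier sheaf of a polynomial of degree at most $D$ on $\Aff^r$ has total compactly supported Betti number $O(D)^{r+1}$. Now $\widetilde X$ is a disjoint union of $2^m$ pieces $\Gm\times\Aff^r$ with $r\leq m$, and on each piece $\alpha(u^k)$ has degree at most $k(m+1)$. Hence, uniformly in $\alpha$,
\begin{equation}\label{betti}
\sum_i\dim H^i_c(\widetilde X,\LL)\leq B,\qquad B=M^{O(m)}.
\end{equation}

We next show that the cohomology in high degrees comes from $\Sigma_\alpha$. Put $\K=R\pi_!\LL$, so that $H^i_c(\widetilde X,\LL)=H^i(X,\K)$. Locally on $X$, the complex $\K$ is the pullback by $F$ of the complex $\K_0$ on $\Aff^1$ which represents $y\mapsto\sum_{c\neq0}e(c^ky)$. Write $j:\Gm\to\Aff^1$ for the inclusion. Geometrically, $\K_0$ is the direct sum of the Fourier transforms of the Kummer sheaves $j_!\LL_\chi$ with $\chi^k=1$. Thus
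$$
\K_0\cong\bigoplus_{\chi^k=1}Rj_*\LL_{\overline\chi}\,[-1].
$$
For $\chi\neq1$ see \cite[1.4.3]{La}; for $\chi=1$, transform the nonsplit sequence $0\to j_!\Ql\to\Ql\to\delta_0\to0$.

This has two consequences. First, $\K$ is a single sheaf in degree $1$ on the affine variety $X\setminus Z$, so $H^i(X\setminus Z,\K)=0$ for $i>m+1$. Second, by smooth base change, the local cohomology of $\K$ along $Z$ is supported on $\Sigma_\alpha$. The localization sequence and Lemma \ref{sing} therefore give
\begin{equation}\label{split}
H^i(X,\K)\cong\bigoplus_GH^i_{C_G}(X,\K)\qquad(i\geq m+3),
\end{equation}
where $G$ runs over the denominators of $\alpha$ over $\Fb$ with $C_G\neq\emptyset$. The summands are preserved by $\tau$ and permuted by $\Fr$. Only those with $G$ defined over $\F_q$ contribute to the trace. Hence
\begin{equation}\label{decomp}
\Big|T(\alpha)-\sum_{G\text{ over }\F_q}L_G(\alpha)\Big|\leq Bq^{(m+2)/2},
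\end{equation}
where
$$
L_G(\alpha)=\sum_{i\geq m+3}(-1)^i\tr\big(\tau\Fr\,|\,H^i_{C_G}(X,\K)\big).
$$

Fix one such $G$, of degree $d$. Letting $\alpha$ vary defines $\K$ on $X\times\A_G$. Let $\iota$ be the inclusion of $C_G\times\A_G$. By Lemma \ref{normal}, $\iota^!\K$ is \'etale locally the pullback of a complex on a fixed closed subset of $\Aff^m$. So it is locally acyclic over $\A_G$, and its formation commutes with restriction to the fibres. As $C_G$ is proper, the groups $H^i_{C_G}(X,\K)$ are the stalks of mixed lisse sheaves on $\A_G$ \cite[Th. finitude]{SGA}. After splitting these sheaves by the eigenvalues of $\tau$, we see that $L_G$ is a function of the kind considered in Lemma \ref{weights}.

It remains to bound its mean square. Let $Q=q^\nu$, and let $T_\nu$ be the sum $T$ formed over $\F_Q$. Averaging over all the $Q^d$ functionals annihilated by $G$, we find
$$
\E_\alpha|T_\nu(\alpha)|^2=\sum_{u^k\equiv v^k\,({\rm mod}\,G)}\Lambda(u)\Lambda(v)\ll_{k,m}Q^{m+1}+Q^{2m+2-d}.
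$$
Indeed, if $u$ is coprime to $G$, then $v$ lies in one of at most $k^d$ classes modulo $G$, and each class contains at most $\max\{1,Q^{m+1-d}\}$ forms. There are at most $dQ$ forms with $\Lambda\neq0$ which are not coprime to $G$.

On the open set of Lemma \ref{generic}, the sum in (\ref{decomp}) consists of $L_G$ alone, over every $\F_Q$. So the hypothesis of Lemma \ref{weights} holds with $\omega=\max\{m+2,\,2m+2-d\}$. It follows that, for every $\F_q$-rational $\alpha\in\A_G$,
$$
|L_G(\alpha)|\leq q^{m+1-\frac12\min\{d,m\}}\sum_{i\geq m+3}\dim H^i_{C_G}(X,\K).
$$
Every denominator of $\alpha$ has degree at least $d(\alpha)$. Combining this bound with (\ref{betti}), (\ref{split}) and (\ref{decomp}), we get
$$
|T(\alpha)|\leq2Bq^{m+1-\frac12\min\{d(\alpha),m\}}.
$$
If $d(\alpha)>m/2$, then $2B\leq M^{O(\min\{d(\alpha),m\})}$, and this is the required estimate. If $d(\alpha)\leq m/2$, we use Lemma \ref{small} instead.\qed

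\end{document}
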